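\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\numberwithin{equation}{section}
\newtheorem{lm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{re}{Remark}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}

\title{Trivial centralizers for $C^\infty$-generic partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Smale's twelfth problem asks whether a diffeomorphism of a closed manifold can be approximated by one that commutes only with its iterates. In the $C^\infty$ topology, positive answers were known for uniformly hyperbolic systems and near some special partially hyperbolic ones. In this paper the problem is solved for all partially hyperbolic diffeomorphisms: a $C^\infty$-residual set of them has trivial centralizer. One uniformly contracted or expanded bundle suffices, and nothing is assumed about the center dimension, bunching, accessibility or periodic points. The proof solves the conjugacy equation approximately along stable leaves and shows that it has far fewer solutions than there are small perturbations. Furthermore, the result holds in the volume-preserving and symplectic groups, where it extends to diffeomorphisms with a dominated splitting and to those with a Lyapunov exponent bounded away from zero.
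\end{abstract}

\parskip 6pt

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ manifold of dimension $d\ge 2$ and let $f\in\Diff^\infty(M)$. The \emph{centralizer} $Z(f)$ is the group of all solutions $g\in\Diff^\infty(M)$ of the equation
\begin{equation}\label{comm}
g\circ f=f\circ g .
\end{equation}
It is called \emph{trivial} if it consists of the iterates $f^k$, $k\in\Z$. A diffeomorphism with trivial centralizer has no smooth symmetry other than the passage of time. The twelfth of Smale's problems \cite{Smale98} asks whether such diffeomorphisms are dense. In the stronger form given in \cite[Question 1]{BCW}, it asks whether they are residual. The same questions make sense in each group $\Diff^r(M)$.

Kopell \cite{Kopell} gave a positive answer on the circle for $r\ge2$. For $r=1$, Bonatti, Crovisier and Wilkinson proved residuality on every manifold \cite{BCW}, and also in the conservative groups \cite{BCWc}. Their proofs depend on the closing and connecting lemmas and on perturbations which are small only in the $C^1$ topology.

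In the $C^\infty$ topology, Palis and Yoccoz treated Axiom A diffeomorphisms with strong transversality \cite{PY1} and Anosov diffeomorphisms of tori \cite{PY2}. Fisher \cite{Fisher} replaced transversality with the no-cycle condition, and Rocha and Varandas \cite{RV} dealt with hyperbolic basic sets. These arguments start from hyperbolic periodic orbits, which a commuting diffeomorphism generically has to preserve.

The partially hyperbolic case is harder because periodic orbits may be absent. Burslem \cite{Burslem} obtained generic triviality near certain models with one-dimensional center, such as time-one mappings of Anosov flows. Later works describe the centralizer in dimension three or near algebraic systems (see \cite{BG,DWX,WW}). To the best of our knowledge, no $C^\infty$ result covered partially hyperbolic diffeomorphisms in general.

In this paper we prove that the centralizer is trivial on a residual subset of the open set of all partially hyperbolic $C^\infty$ diffeomorphisms (Theorem \ref{thm-PH}). We also prove a nonuniform version for conservative diffeomorphisms (Theorem \ref{thm-cons}).

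One ingredient of our approach, the use of stable leaves, follows the work of Zhang, Zhang and Jarczyk \cite{ZZJ} on linearization at a hyperbolic fixed point. They use invariant foliations to reduce a conjugacy equation to equations for contractions, and they approximate the solutions by iterating the dynamics. They then obtain H\"older exponents by stopping the iteration when an exponentially small bound meets an exponentially large Lipschitz bound \cite[Lemma 4]{ZZJ}. A similar balance of bounds appears in our treatment of the conjugacy equation (\ref{comm}). In our setting it gives estimates for the number of possible solutions.

There are three steps. First, we show that the restriction of $g$ to a stable curve is determined up to an error $\varepsilon$ by one of $O(\varepsilon^{-\beta})$ choices. Since about $s^{d-1}$ curves determine a polynomial of degree $s$, the future of the orbits leaves few choices for the Taylor polynomial of $g$. Second, the past of each orbit imposes a condition on $Dg$. A polynomial perturbation of degree comparable to $s$ can violate about $s^d$ of these conditions independently, and this defeats all the choices. Third, both steps involve orbit segments of length $O(\log(1/\varepsilon))$ only. This leaves enough room to cut off the perturbation while keeping it $C^\infty$-small.

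Some further ingredients have well-known origins. That a smooth symmetry of a contraction is determined by a finite jet goes back to \cite{Sternberg,Kopell}; see \cite{GK} for contracting foliations. Interpolation on grids placed along leaves is used in Journ\'e's lemma \cite{Journe}. Perturbation by interpolation polynomials, combined with a count of discretized data, appears in the work of Kaloshin and Hunt \cite{KH}. The compactness argument in Lemma \ref{lm-persist} and the final passage from a bounded exponent to a constant one follow \cite{BCW}.

Section 2 collects the results we quote and two elementary lemmas. Section 3 introduces the sets on which we perturb. Sections 4, 5 and 6 carry out the three steps. The theorems are stated and proved in Section 7, and Section 8 says what they leave open.

\section{Preliminaries}

Throughout, $\cD$ is either $\Diff^\infty(M)$ or the subgroup preserving a given smooth volume form or symplectic form $\omega$. In the last two cases we call $\cD$ \emph{conservative}. With the $C^\infty$ topology, $\cD$ is a Baire space. The centralizer $Z(f)$ is always taken in the whole group $\Diff^\infty(M)$.

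We regard $M$ as a submanifold of a Euclidean space and write $|x-y|$ for the distance and $\vol$ for the induced volume. A change of embedding alters both by bounded factors. We often write $gf$ for $g\circ f$. The letters $C$ and $c$ denote positive constants which may change from line to line.

A continuous invariant splitting $TM=E_1\oplus E_2$ into nonzero bundles is \emph{dominated} if there is $\lambda\in(0,1)$ such that
\begin{equation}\label{dom}
\|Df^n|_{E_1(x)}\|\,\|Df^{-n}|_{E_2(f^nx)}\|\le C\lambda^n,\qquad \forall x\in M,\ \forall n\ge0 .
\end{equation}
If also $\|Df^n|_{E_1}\|\le C\lambda^n$, we call $E_1$ a \emph{strong stable bundle}. We say that $f$ is \emph{partially hyperbolic} if $f$ or $f^{-1}$ has a strong stable bundle. This includes the usual case $TM=E^s\oplus E^c\oplus E^u$. Domination and partial hyperbolicity are open conditions.

We use three classical facts.

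{\bf (F1)} (\cite{Smale63}, and \cite{Robinson} for conservative $\cD$.) For $f$ in a residual subset of $\cD$, every iterate $f^j$, $j\ne0$, has finitely many fixed points.

{\bf (F2)} (\cite{BP,HPS,PS72}; see also \cite{BW}.) A strong stable bundle of $f\in\Diff^\infty(M)$ is tangent to an invariant foliation whose local leaves form a continuous family of $C^1$ discs. The manifold is covered by finitely many foliation boxes whose plaques $W$ satisfy
\begin{equation}\label{contr}
|f^jw-f^jw'|\le C_0\lambda^j|w-w'|,\qquad \forall w,w'\in W,\ \forall j\ge0,
\end{equation}
with constants $C_0>0$ and $\lambda\in(0,1)$. In each box, the conditional probability measures of $\vol$ on the plaques have uniformly bounded densities with respect to the leaf volume.

{\bf (F3)} (\cite{Pesin,PS89,BaP}.) Suppose that $f\in\Diff^\infty(M)$ preserves a smooth volume. Up to a null set, the points having a negative Lyapunov exponent form a countable union of compact sets $\Lambda$ with the following properties. There is a continuous family of $C^1$ discs $W(z)$ of positive dimension, centered at $z\in\Lambda$, which satisfy (\ref{contr}) with constants depending on $\Lambda$. The sets $W(z)\cap\Lambda$ form a measurable partition of $\Lambda$, and the conditional measures of $\vol$ are absolutely continuous with respect to the leaf volume.

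The first lemma says that the symmetries of a generic diffeomorphism survive perturbation.

\begin{lm}\label{lm-persist}
There is a residual set $\cR_0\subset\cD$ with the following property. Let $f\in\cR_0$, $g_0\in Z(f)$, $k\ge1$, and let $\cN$ be a neighborhood of $g_0$ in $C^k(M,M)$. Then every $F\in\cD$ sufficiently close to $f$ commutes with an element of $\cN$.
\end{lm}

{\bf Proof.} For integers $k,K\ge1$, let $\mathcal G_{k,K}$ be the closure in $C^k(M,M)$ of the set of smooth mappings with $C^{k+1}$ norm at most $K$. It is compact by the Arzel\`a--Ascoli theorem. Let $\mathcal B$ range over the closed balls of $C^k(M,M)$ with rational radius and with center in a fixed countable dense set. By compactness, each of the countably many sets
\[
\mathcal C(k,K,\mathcal B):=\{F\in\cD:\ gF=Fg\ \text{ for some } g\in\mathcal G_{k,K}\cap\mathcal B\}
\]
is closed, so its boundary is nowhere dense. Let $\cR_0$ be the complement of the union of these boundaries. Given $f,g_0,k$ and $\cN$, choose $K$ and $\mathcal B$ with $g_0\in\mathcal G_{k,K}$ and $g_0\in\mathcal B\subset\cN$. Then $f$ belongs to $\mathcal C(k,K,\mathcal B)$, and hence to its interior. \quad$\Box$

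\begin{lm}\label{lm-interp}
For each integer $s\ge1$ there are $\theta,C>0$ with the following property. Let $\Gamma$ be the grid $\{0,1/s,\dots,1\}^d$ in any orthonormal basis of $\R^d$. Let $x\in\R^d$, $\rho>0$, and let $B$ be the closed ball with center $x$ and radius $(d+1)\rho$. If $S\subset B$ contains a point within distance $\theta\rho$ of each point of $x+\rho\Gamma$, then every vector-valued $C^{s+1}$ function $u$ on $B$ satisfies
\[
\sup_B|u|+\rho\sup_B\|Du\|\le C\Big(\sup_S|u|+\rho^{s+1}\sup_B\|D^{s+1}u\|\Big).
\]
\end{lm}

{\bf Proof.} By a similarity we may assume that $x=0$, $\rho=1$ and that the basis is standard. It suffices to treat scalar $u$. A polynomial of degree at most $s$ which vanishes on $\Gamma$ is zero. Hence there is $c_s\ge1$ such that every polynomial $Q$ of degree at most $s$ satisfies
\[
\|Q\|_{C^1(B)}\le c_s\max_\Gamma|Q|\le c_s\Big(\sup_S|Q|+\theta\|Q\|_{C^1(B)}\Big).
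\]
With $\theta:=1/(2c_s)$ this gives $\|Q\|_{C^1(B)}\le2c_s\sup_S|Q|$. Apply this to the Taylor polynomial $Q$ of $u$ at $0$, for which $\|u-Q\|_{C^1(B)}\le C\sup_B\|D^{s+1}u\|$. \quad$\Box$

\section{Blocks}

We call a compact set $\Lambda\subset M$ a \emph{block} for $f$ if the following hold for some $\lambda\in(0,1)$ and $C>0$.
\begin{description}
\item[(B1)] There are $C^1$ curves $\gamma_z:[0,t_0]\to M$, depending continuously on $z\in\Lambda$ in the $C^1$ topology, such that $\gamma_z(0)=z$, $\gamma_z'(0)\neq0$ and
\[
|f^j\gamma_z(t)-f^jz|\le C\lambda^jt,\qquad\forall j\ge0,\ \forall t\in[0,t_0].
\]
\item[(B2)] $\min_{|u|=1}|Df^{-n}(z)u|\le C\lambda^n\|Df^{-n}(z)\|$ for all $z\in\Lambda$ and $n\ge0$.
\item[(B3)] For each $K\ge1$ there are $j_K$ and $C_K$ such that
\[
\vol\{z\in\Lambda:\ |gf^jz-z|\le\varepsilon\}\le C_K\varepsilon
\]
whenever $\varepsilon>0$, $|j|\ge j_K$, and $g$ is a homeomorphism of $M$ such that $g$ and $g^{-1}$ are $K$-Lipschitz.
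\end{description}
A compact subset of a block is a block, and the notion does not depend on the embedding of $M$.

The verification of (B3) rests on one observation. If a disc $W$ satisfies (\ref{contr}), $g$ is $K$-Lipschitz and $KC_0\lambda^j\le1/2$, then
\begin{equation}\label{diam}
\mathrm{diam}\{w\in W:\ |gf^jw-w|\le\varepsilon\}\le4\varepsilon ,
\end{equation}
because two points of this set satisfy $|w-w'|\le2\varepsilon+|w-w'|/2$. For $W$ in a compact family of $C^1$ discs of positive dimension, the set in (\ref{diam}) therefore has leaf volume at most $C\varepsilon$.

\begin{lm}\label{lm-PH}
If $f\in\Diff^\infty(M)$ has a strong stable bundle, then every point of $M$ has a neighborhood which is a block.
\end{lm}

{\bf Proof.} On a small compact neighborhood, parametrize the local leaves given by (F2) continuously and take a radius of each. This gives (B1). Condition (B2) follows from (\ref{dom}) by taking $u\in E_2(z)$. For $j>0$, (B3) follows from (\ref{diam}) and (F2).

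For negative times, let $j>0$ be large and put $Y:=\{z\in M:|gf^{-j}z-z|\le\varepsilon\}$. Every $y\in f^{-j}(Y)$ satisfies $|g^{-1}f^jy-y|\le K\varepsilon$. By (\ref{diam}) and (F2), the set $f^{-j}(Y)$ has conditional measure at most $CK\varepsilon$ in each plaque. The function $\log|\det Df|$ is Lipschitz, so by (\ref{contr}) the ratio of any two values of $|\det Df^j|$ on a plaque is bounded independently of $j$. Summing over the finitely many boxes $Q$, we obtain
\[
\vol(Y)=\int_{f^{-j}(Y)}|\det Df^j|\le CK\varepsilon\sum_Q\int_Q|\det Df^j|\le C_K\varepsilon ,
\]
since each of the last integrals equals $\vol(f^jQ)\le\vol(M)$. \quad$\Box$

\begin{lm}\label{lm-Pesin}
If $f\in\Diff^\infty(M)$ preserves a smooth volume, then the set of points having a nonzero Lyapunov exponent is, up to a null set, a countable union of blocks.
\end{lm}

{\bf Proof.} The exponents add up to zero, so almost every such point has both a positive and a negative exponent. Intersect the sets given by (F3) for $f$ with those given for $f^{-1}$. Up to a null set, each intersection is a countable union of compact sets on which both conditional densities are bounded and, by Oseledets' theorem, (B2) holds with uniform constants. On such a set the discs for $f$ give (B1). Inequality (\ref{diam}) gives (B3), for $j>0$ with the discs for $f$ and for $j<0$ with the discs for $f^{-1}$. \quad$\Box$

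\section{The conjugacy equation along stable curves}

This section and the next two prove the following lemma.

\begin{lm}\label{lm-key}
Let $f\in\cD$ and $g_0\in\Diff^\infty(M)$. Suppose that $f$ has a block $\Lambda$ of positive volume such that, for all $z\in\Lambda$,
\begin{equation}\label{free}
f^jz\ne z\quad\forall j\neq0,\qquad\qquad g_0f^jz\ne z\quad\forall j\in\Z .
\end{equation}
Then there are an integer $k$, a neighborhood $\cN$ of $g_0$ in $C^k(M,M)$ and a sequence $F_n\to f$ in $\cD$ such that no $F_n$ commutes with an element of $\cN$.
\end{lm}

We begin by fixing the data of the proof. We are free to replace $\Lambda$ with a compact subset of positive volume.

\emph{Coordinates.} We may assume that $\Lambda$ lies in an open coordinate ball $\Omega$ which is relatively compact in the domain of a chart $\kappa$. If $\cD$ is conservative, we take $\kappa$ such that $\omega$ is the standard form. We choose an embedding $M\subset\R^\nu$ which agrees with $(\kappa,0)$ on $\Omega$. For instance, if $\iota$ is the original embedding, one can use
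\[
\big(\varphi_2\kappa,\ (1-\varphi_1)\iota,\ 1-\varphi_1\big),
\]
where $\varphi_1,\varphi_2$ are bump functions in the chart, $\varphi_1=1$ on $\Omega$ and $\varphi_2=1$ near the support of $\varphi_1$. Thus $\Omega$ is a ball in $\R^d\subset\R^\nu$.

\emph{Exponents.} Let $\pi$ be a smooth retraction of a compact tubular neighborhood onto $M$. By the chain rule there are $L>1$ and a neighborhood $\cV$ of $f$ in $\cD$ such that, for $\Phi\in\cV$ and $j\ge1$, the mappings $\Phi^{\pm j}$ are $L^j$-Lipschitz and the first and second derivatives of $\Phi^{\pm j}\circ\pi$ are bounded by $L^j$. Choose an integer $q\ge 1$ and define $\beta$ by
\begin{equation}\label{def-q}
L\lambda^{q}\le\lambda,\qquad \beta:=\nu q^{d+1}.
\end{equation}
Then choose an integer $m$ so large that, with $s:=16mdq$,
\begin{equation}\label{def-m}
\tfrac12(m+1)^d\ge 3q\beta(s+1)^{d-1}+1 .
\end{equation}
This is possible because the two sides have degrees $d$ and $d-1$ in $m$. Put $k:=s+1$.

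\emph{Grids.} Reparametrize the curves in (B1) so that $|\gamma_z'(0)|=1$. Let $\theta$ be given by Lemma \ref{lm-interp}. After shrinking $\Lambda$, there is a unit vector $v\in\R^d$ with $|\gamma'_z(0)-v|\le\theta/2$ on $\Lambda$. Put
\[
I:=\{0,1/m,\dots,1\}^d\subset\R^d,\qquad I':=\{0,1/s,\dots,1\}^{d-1}\subset v^\perp ,
\]
where $I'$ is written in an orthonormal basis of $v^\perp$.

\emph{The neighborhood $\cN$.} Choose $K\ge1$ and a bounded $C^k$ neighborhood $\cN$ of $g_0$ consisting of diffeomorphisms $g$ such that $g^{\pm1}$ are $K$-Lipschitz. By (\ref{free}) and compactness, after shrinking $\cN$ the numbers $|gf^jz-z|$ with $|j|<j_K$ and $|f^jz-z|$ with $0<|j|<j_K$ are bounded away from zero for $z\in\Lambda$ and $g\in\cN$. Together with (B3) this gives
\begin{equation}\label{rare}
\vol\{z\in\Lambda:\ |gf^jz-z|\le\varepsilon\}\le C\varepsilon,\qquad\forall\varepsilon>0,
\end{equation}
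both for $g\in\cN$, $j\in\Z$ and for $g=\id$, $j\neq0$.

\emph{Scales.} From now on $n$ is a sufficiently large integer. The constants $C$ and $c$ may depend on all the data above, but not on $n$ or on any later choice. Put
\[
T:=3qn,\qquad \eta:=\lambda^{n/2},\qquad \rho:=\lambda^{n/(8md)},\qquad\sigma:=e^{-\sqrt n}.
\]
Then $\rho/\sigma\to0$ and $\rho^s=\lambda^{2qn}$. By (\ref{def-q}),
\begin{equation}\label{scales}
\lambda^T\le\rho^{s+1},\qquad L^{2n}\rho^s\le\lambda^n .
\end{equation}
Let
\[
\Lambda_n:=\{x\in\Lambda:\ x+\rho e\in\Lambda\ \text{ for all } e\in I\cup I'\}.
\]
Translation is continuous in $L^1(\R^d)$, so $\vol(\Lambda_n)\to\vol(\Lambda)>0$. For $x\in\Lambda_n$ we call the points of $x+\rho I$ the \emph{nodes}, and we put
\[
S(x):=\bigcup_{e\in I'}\gamma_{x+\rho e}([0,\rho]).
\]
We have $\gamma_z(t)=z+t\gamma_z'(0)+o(t)$ uniformly on $\Lambda$. Hence Lemma \ref{lm-interp} applies to $S(x)$ with the grid $\Gamma=I'+\{0,1/s,\dots,1\}v$, and its ball $B$ contains the nodes.

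A mapping which conjugates $f$ to $\Phi$ along a forward orbit equals $\Phi^{-T}gf^T$ at the initial point. The next lemma counts the possible values of this expression on $S(x)$.

\begin{lm}\label{lm-classes}
For each $x\in\Lambda_n$, the set $\cN$ can be divided into at most $C\lambda^{-\beta T(s+1)^{d-1}}$ classes such that any $g,g'$ in the same class satisfy
\[
|\Phi^{-T}gf^Tw-\Phi^{-T}g'f^Tw|\le C\rho^{s+1},\qquad\forall w\in S(x),\ \forall\Phi\in\cV .
\]
\end{lm}

{\bf Proof.} Let $z\in x+\rho I'$. By (B1), the curve $f^T\gamma_z$ lies within distance $C\lambda^T$ of $f^Tz$. From a fixed finite atlas choose a chart containing a ball of fixed radius about $f^Tz$. In this chart $g:M\to\R^\nu$ has at most $\nu q^d$ scalar partial derivatives of orders $0,\dots,q-1$ at $f^Tz$, and they are bounded on $\cN$. Record, for each of them, the interval $[i\lambda^{qT},(i+1)\lambda^{qT})$, $i\in\Z$, in which it lies. There are at most $C\lambda^{-\beta T}$ records.

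Since $\cN$ is bounded in $C^q$, Taylor's formula shows that two mappings with the same record differ by at most $C\lambda^{qT}$ on $f^T\gamma_z$. After applying $\Phi^{-T}$, the difference is at most
\[
CL^T\lambda^{qT}\le C\lambda^T\le C\rho^{s+1}
\]
by (\ref{def-q}) and (\ref{scales}). Define the classes by the records at all the $(s+1)^{d-1}$ points $z$. \quad$\Box$

\section{Perturbations in one ball}

Let $\mathfrak g$ be the Lie algebra of the linear symplectic group of $\R^d$ in the symplectic case, and $\mathfrak{sl}(d,\R)$ in the other two cases. Fix a basis $E_1,\dots,E_b$ of $\mathfrak g$. The corresponding group acts transitively on $\R^d\setminus\{0\}$, so $\mathfrak gu=\R^d$ for $u\neq0$. By compactness,
\begin{equation}\label{trans}
\max_i|\langle\xi,E_iu\rangle|\ge c\qquad\text{for all unit vectors }\xi,u\in\R^d .
\end{equation}
Let $\mathfrak g_n$ be the finite set of matrices $\sum_i t_iE_i$ with all $t_i\in\eta^2\Z\cap[0,\eta]$. Our set of parameters is $\cA:=(\mathfrak g_n)^I$.

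Given $A\in\mathfrak g$, $z\in\R^d$ and a smooth function $\psi$, we define a vector field $X[\psi,A,z]$ in the variable $w=z+y$. In the symplectic case write $A=JH$, where $J$ is the standard symplectic matrix and $H$ is symmetric, and put
\[
X[\psi,A,z]:=J\nabla\big(\tfrac12\psi\langle Hy,y\rangle\big)=\psi Ay+\tfrac12\langle Hy,y\rangle J\nabla\psi .
\]
In the other cases put
\[
X[\psi,A,z]:=\psi Ay+\tfrac1d\big(\langle\nabla\psi,y\rangle Ay-\langle\nabla\psi,Ay\rangle y\big).
\]
The first field is Hamiltonian. The second is divergence-free: since $\mathrm{tr}\,A=0$, its two summands have divergences $\langle\nabla\psi,Ay\rangle$ and $-\langle\nabla\psi,Ay\rangle$. If $\psi(z)=1$, both fields vanish at $z$ and have derivative $A$ there. Both vanish together with their first derivatives wherever $\psi$, $D\psi$ and $D^2\psi$ vanish.

For $e\in I$ let $\ell_e$ be the product Lagrange polynomial, of degree $md$, which equals $1$ at $e$ and $0$ on $I\setminus\{e\}$. Let $\varrho$ be a smooth function supported in the open unit ball of $\R^d$ and equal to $1$ on the ball of radius $1/2$. For $x\in\Lambda_n$ and $\mathbf A=(A_e)_{e\in I}\in\cA$ put
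\[
\psi_e(w):=\varrho\Big(\frac{w-x}{\sigma}\Big)\,\ell_e\Big(\frac{w-x}{\rho}\Big)^3,\qquad
X_{x,\mathbf A}:=\sum_{e\in I}X[\psi_e,A_e,x+\rho e].
\]
Let $h_{x,\mathbf A}\in\cD$ be the time-one mapping of $X_{x,\mathbf A}$. It is supported in the ball with center $x$ and radius $\sigma$. Since the nodes are zeros of the field,
\begin{equation}\label{nodes}
h_{x,\mathbf A}(x+\rho e)=x+\rho e,\qquad Dh_{x,\mathbf A}(x+\rho e)=\exp A_e,\qquad\forall e\in I .
\end{equation}
Moreover, for every fixed $r$,
\begin{equation}\label{small}
\|X_{x,\mathbf A}\|_{C^r}\le C_r\,\eta\,\rho^{-3md}\sigma^{-r-1}=C_r\lambda^{n/8}e^{(r+1)\sqrt n}\longrightarrow0\qquad(n\to\infty).
\end{equation}
Thus $h_{x,\mathbf A}\to\id$ in the $C^\infty$ topology, uniformly in $x$ and $\mathbf A$.

Given $x\in\Lambda_n$ and $\Phi\in\cV$, we call $\mathbf A\in\cA$ \emph{compatible with $(x,\Phi)$} if some $g\in\cN$ satisfies
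\begin{align}
g\,h_{x,\mathbf A}^{-1}&=\Phi^{-T}gf^T &&\text{on } S(x),\label{future}\\
\Phi^{-n}g&=gf^{-n}&&\text{in a neighborhood of each node}.\label{past}
\end{align}

\begin{lm}\label{lm-count}
For all $x\in\Lambda_n$ and $\Phi\in\cV$, the proportion of the elements of $\cA$ which are compatible with $(x,\Phi)$ is at most $C\lambda^n$.
\end{lm}

{\bf Proof.} Fix a class from Lemma \ref{lm-classes} and consider the pairs $(\mathbf A,g)$ which satisfy (\ref{future}) and (\ref{past}) with $g$ in that class. Assuming that there are any, fix one such pair $(\mathbf A',g')$ and let $(\mathbf A,g)$ be an arbitrary one. Put
\[
\tilde g:=gh_{x,\mathbf A}^{-1},\qquad \tilde g':=g'h_{x,\mathbf A'}^{-1},\qquad G:=\Phi^{-n}\tilde g,\qquad G':=\Phi^{-n}\tilde g'.
\]
By (\ref{small}), $\tilde g$ and $\tilde g'$ are bounded in $C^{s+1}$. By (\ref{future}) and Lemma \ref{lm-classes}, they differ by at most $C\rho^{s+1}$ on $S(x)$. Lemma \ref{lm-interp} shows that, at each node $z=x+\rho e$,
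\[
|\tilde g(z)-\tilde g'(z)|+\|D\tilde g(z)-D\tilde g'(z)\|\le C\rho^s .
\]
Let $a:=\|Df^{-n}(z)\|\ge L^{-n}$. The bounds for the derivatives of $\Phi^{-n}\circ\pi$ and (\ref{scales}) give
\begin{equation}\label{GG}
\|DG(z)-DG'(z)\|\le CL^n\rho^s\le C\lambda^nL^{-n}\le C\lambda^na .
\end{equation}

On the other hand, (\ref{past}) says that $Gh_{x,\mathbf A}=gf^{-n}$ near $z$. By (\ref{nodes}),
\begin{equation}\label{chain}
DG(z)\exp A_e=Dg(f^{-n}z)\,Df^{-n}(z).
\end{equation}
The same identity for the fixed pair gives $\|DG'(z)\|\ge ca$. By (B2) there is a unit vector $u_e$, depending only on $z$ and $n$, with $|Df^{-n}(z)u_e|\le C\lambda^na$. Then (\ref{GG}) and (\ref{chain}) yield
\[
|DG'(z)(\exp A_e)u_e|\le C\lambda^na\le C\lambda^n\|DG'(z)\| .
\]
Let $\xi_e$ be a unit vector at which $DG'(z)$ attains its norm. By the singular value decomposition, $|DG'(z)y|\ge\|DG'(z)\|\,|\langle\xi_e,y\rangle|$ for all $y\in\R^d$. Since $\lambda^n=\eta^2$ and $\exp A_e=\id+A_e+O(\eta^2)$, we conclude that
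\begin{equation}\label{slab}
|\langle\xi_e,u_e\rangle+\langle\xi_e,A_eu_e\rangle|\le C\eta^2,\qquad\forall e\in I .
\end{equation}
The vectors $\xi_e$ and $u_e$ do not depend on $(\mathbf A,g)$.

By (\ref{trans}), one of the coordinates $t_i$ of $A_e$ enters (\ref{slab}) with a coefficient of modulus at least $c$. When the other coordinates are fixed, at most $C$ values of $t_i$ satisfy (\ref{slab}), out of at least $\eta^{-1}$. Thus the class accounts for a proportion at most $(C\eta)^{(m+1)^d}$ of $\cA$. Summing over the classes and using (\ref{def-m}), we obtain the bound
\[
C\lambda^{-3qn\beta(s+1)^{d-1}}\lambda^{n(m+1)^d/2}\le C\lambda^n .\quad\Box
\]

\section{Choice of the balls}

Equations (\ref{future}) and (\ref{past}) follow from commutation only if the orbits involved, and their images under $g$, avoid the perturbation. Since $g$ is not known in advance, we perturb in many balls, at least one of which will be suitable. Put $P:=n^{2d+1}$.

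\begin{lm}\label{lm-balls}
There are points $x_1,\dots,x_P\in\Lambda_n$ such that the closed balls $B_l\subset\Omega$ with center $x_l$ and radius $\sigma$, and the sets
\[
O_l:=\bigcup_{j=1}^{T}f^j(S(x_l))\ \cup\ \bigcup_{j=1}^{n}f^{-j}(x_l+\rho I),
\]
have the following properties.
\begin{description}
\item[(C1)] The balls are pairwise disjoint, and $O_l\cap B_i=\emptyset$ for all $l$ and $i$.
\item[(C2)] For every $g\in\cN$ there is an $l$ such that $g(B_l\cup O_l)\cap B_l=\emptyset$.
\end{description}
\end{lm}

{\bf Proof.} Choose $x_1,\dots,x_P$ independently and uniformly in $\Lambda_n$. For $e\in I\cup I'$, the point $z_{l,e}:=x_l+\rho e$ lies within distance $d\rho$ of $x_l$, and its distribution is at most $C\,\vol|_\Lambda$. By (B1), every point of $O_l$ is within distance $C\rho$ of a point $f^jz_{l,e}$ with $0<|j|\le T$.

Consider the events
\[
|f^jz_{l,e}-x_i|\le3\sigma,\qquad |j|\le T,\quad e\in I\cup I',\quad (i,j)\neq(l,0).
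\]
If $i\ne l$, such an event has probability at most $C\sigma^d$ by independence. If $i=l$, it has probability at most $C\sigma$ by (\ref{rare}) with $g=\id$. The probability that at least one of them occurs is therefore at most $CP^2T\sigma$, which tends to zero. If none occurs, then (C1) holds, because $0\in I$ and $\rho/\sigma\to0$.

Next put $\tau:=n^{-2}$. A $K$-Lipschitz mapping is determined up to $\tau$ by its values, rounded to precision $c\tau$, at $C\tau^{-d}$ points. Hence there is a set $\cN_n\subset\cN$, which is $\tau$-dense in the $C^0$ distance, with at most $\exp(Cn^{2d}\log n)$ elements. Fix $g\in\cN_n$ and call $l$ \emph{unsuitable} for $g$ if
\[
|gf^jz_{l,e}-x_l|\le2\tau\qquad\text{for some } |j|\le T \text{ and } e\in I\cup I'.
\]
By (\ref{rare}) this has probability at most $CT\tau\le1/2$, and these events are independent for different $l$. The probability that all $l$ are unsuitable for some $g\in\cN_n$ is thus at most $2^{-P}\exp(Cn^{2d}\log n)$, which also tends to zero.

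Outside this event, for every $g\in\cN$ there is an $l$ with $|gf^jz_{l,e}-x_l|>\tau$ for all $|j|\le T$ and $e\in I\cup I'$. Each point of $B_l\cup O_l$ is within distance $\sigma$ of one of the points $f^jz_{l,e}$, and $(K+1)\sigma<\tau$. This gives (C2). \quad$\Box$

{\bf Proof of Lemma \ref{lm-key}.} Fix the points given by Lemma \ref{lm-balls}. For $\mathbf A^1,\dots,\mathbf A^P\in\cA$ put
\[
h_l:=h_{x_l,\mathbf A^l},\qquad F:=f\,h_1\cdots h_P,\qquad\Phi_l:=Fh_l^{-1}.
\]
The supports are disjoint, so the $h_l$ commute and $\Phi_l$ does not depend on $\mathbf A^l$. For the same reason, (\ref{small}) holds for any sum of the fields $X_{x_l,\mathbf A^l}$. Hence $F$ and all $\Phi_l$ tend to $f$ in $\cD$ as $n\to\infty$, uniformly in the parameters. In particular, $\Phi_l\in\cV$.

Choose the parameters independently and uniformly in $\cA$. Condition on all of them except $\mathbf A^l$. By Lemma \ref{lm-count}, $\mathbf A^l$ is compatible with $(x_l,\Phi_l)$ with probability at most $C\lambda^n$. Since $CP\lambda^n<1$, we can fix the parameters so that this happens for no $l$. Let $F_n$ be the resulting $F$.

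Suppose that $g\in\cN$ commutes with $F$, and take $l$ as in (C2). Note that $F=f$ outside the union of the balls and that $F=\Phi_l$ outside $B_l$.

Let $w\in S(x_l)\subset B_l$ and $w':=h_l^{-1}w\in B_l$. Then $Fw'=fw$, and (C1) gives $F^jw'=f^jw\in O_l$ for $1\le j\le T$. By (C2), the points $F^jgw'=gF^jw'$ with $0\le j\le T$ lie outside $B_l$. Therefore
\[
\Phi_l^T\,gh_l^{-1}w=F^Tgw'=gF^Tw'=gf^Tw,
\]
which is (\ref{future}).

Now let $w$ be close to a node in $x_l+\rho I$. Since the balls are closed, (C1) gives $F^{-j}w=f^{-j}w$ for $1\le j\le n$. By (C2), the points $F^{-j}gw=gf^{-j}w$ lie outside $B_l$. Therefore
\[
\Phi_l^n\,gf^{-n}w=F^ngF^{-n}w=gw,
\]
which is (\ref{past}). Thus $\mathbf A^l$ is compatible with $(x_l,\Phi_l)$, a contradiction. \quad$\Box$

\section{Main results}

For $f\in\Diff^\infty(M)$ and $z\in M$ put
\[
\chi_f(z):=\limsup_{n\to\infty}\frac1n\log\|Df^n(z)^{-1}\| .
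\]
At a Lyapunov regular point, $-\chi_f(z)$ is the smallest exponent. We first give a general criterion.

\begin{thm}\label{thm-gen}
There is a residual set $\cR\subset\cD$ such that the following hold for every $f\in\cR$.
\begin{description}
\item[(i)] If $g\in Z(f)$ and $\Lambda$ is a block for $f$, then $g(z)$ lies on the $f$-orbit of $z$ for almost every $z\in\Lambda$.
\item[(ii)] Suppose that there is $\chi_0>0$ such that every nonempty open set contains a block of positive volume on which $\chi_f\ge\chi_0$. Then $Z(f)=\{f^k:k\in\Z\}$.
\end{description}
\end{thm}

{\bf Proof.} Let $\cR$ be the intersection of $\cR_0$ with the residual set in (F1). Let $f\in\cR$ and $g\in Z(f)$. The sets
\[
Y_k:=\{z\in M:\ gz=f^kz\},\qquad k\in\Z,
\]
are closed and $f$-invariant.

Suppose that (i) fails. The periodic points are countable, so $\Lambda\setminus\bigcup_kY_k$ contains a compact set of positive volume without periodic points. This set is a block, and it satisfies (\ref{free}) with $g_0=g$. Then Lemma \ref{lm-key} contradicts Lemma \ref{lm-persist}. This proves (i).

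For (ii), choose $K\ge1$ with $\|Dg^{\pm1}\|\le K$. Let $k\ne0$ and let $z$ be a Lebesgue density point of $Y_k$. For every $i\in\Z$ the mappings $g^i$ and $f^{ki}$ agree on $Y_k$, so their derivatives agree at $z$. Hence $\|Df^{|k|i}(z)^{-1}\|\le K^i$ for $i\ge0$, and therefore
\[
\chi_f(z)\le\frac{\log K}{|k|}.
\]
Put $k_0:=\chi_0^{-1}\log K$. By (i) and the density theorem, almost every point of each block in (ii) belongs to $\bigcup_{|k|\le k_0}Y_k$. This union is thus dense. It is also closed, so it equals $M$.

Let $\Pi$ be the finite set of periodic points of period at most $2k_0$. The sets $Y_k\setminus\Pi$ with $|k|\le k_0$ are pairwise disjoint, are closed in $M\setminus\Pi$, and cover it. Since $d\ge2$, the set $M\setminus\Pi$ is connected and dense. Hence $Y_k=M$ for some $k$, that is, $g=f^k$. \quad$\Box$

\begin{thm}\label{thm-PH}
Let $\cD$ be the group of all, of volume-preserving, or of symplectic $C^\infty$ diffeomorphisms of $M$. The open set of partially hyperbolic elements of $\cD$ contains a $C^\infty$-residual, and hence dense, subset of diffeomorphisms whose centralizer in $\Diff^\infty(M)$ is trivial.
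\end{thm}

{\bf Proof.} Inversion is a homeomorphism of $\cD$, so the set of $f$ such that both $f$ and $f^{-1}$ lie in $\cR$ is residual. Let such an $f$ be partially hyperbolic. Since $Z(f)=Z(f^{-1})$, we may assume that $f$ has a strong stable bundle. Then $\chi_f\ge\log(1/\lambda)$ everywhere. By Lemma \ref{lm-PH}, Theorem \ref{thm-gen}(ii) applies. \quad$\Box$

\begin{thm}\label{thm-cons}
Let $\cD$ be conservative. For every $f$ in a $C^\infty$-residual subset of $\cD$ the following hold.
\begin{description}
\item[(i)] Each $g\in Z(f)$ preserves the orbit of almost every point which has a nonzero Lyapunov exponent.
\item[(ii)] If, for some $\chi_0>0$, the set $\{\chi_f\ge\chi_0\}$ has positive volume in every nonempty open set, then $Z(f)$ is trivial.
\end{description}
\end{thm}

{\bf Proof.} Combine Theorem \ref{thm-gen} with Lemma \ref{lm-Pesin}, recalling that compact subsets of blocks are blocks. \quad$\Box$

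The hypothesis of (ii) holds, for example, if $f$ is ergodic and has a nonzero exponent. It also holds on the following open set.

\begin{cor}
Among the volume-preserving $C^\infty$ diffeomorphisms with a dominated splitting, those with trivial centralizer are $C^\infty$-residual.
\end{cor}

{\bf Proof.} By (\ref{dom}), the largest and the smallest exponent differ by at least $\log(1/\lambda)$ almost everywhere. The $d$ exponents add up to zero, so $\chi_f\ge d^{-1}\log(1/\lambda)$ almost everywhere. Apply Theorem \ref{thm-cons}(ii). \quad$\Box$

Every $C^1$-robustly transitive diffeomorphism of a three-manifold is partially hyperbolic in our sense \cite{DPU,BDP}. Theorem \ref{thm-PH} therefore gives the following.

\begin{cor}
If $d=3$, then among the $C^1$-robustly transitive $C^\infty$ diffeomorphisms of $M$, those with trivial centralizer are $C^\infty$-residual.
\end{cor}

\section{Remarks on the hypotheses}

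\begin{re}{\rm
The smoothness $k$ required of $g$ in Lemma \ref{lm-key} is fixed by (\ref{def-m}), whereas the perturbations tend to zero in every $C^r$ by (\ref{small}). This is why the argument works in the $C^\infty$ topology. It depends on the exponential rates in (B1) and (B2), which allow the amplitude of the perturbation to be smaller than any power of the radius of its support.}
\end{re}

\begin{re}{\rm
Genericity cannot be dropped from Theorem \ref{thm-PH}, since the time-one mapping of an Anosov flow commutes with the whole flow. We do not know whether ``residual'' can be improved to ``open and dense''.}
\end{re}

\begin{re}{\rm
We do not solve Smale's problem on the whole of $\Diff^\infty(M)$. A translation of a torus has no nonempty block, and Theorem \ref{thm-gen} gives no information on regions where the derivatives of the iterates and of their inverses grow subexponentially. The dissipative case of a dominated splitting without a uniformly contracted or expanded bundle is not settled here either, because we cannot verify (B1) there.}
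\end{re}

\end{document}
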